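\documentclass[11pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{parskip}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\P{\mathcal{P}}
\def\C{\mathcal{C}}
\def\I{\mathcal{I}}
\def\F{\mathbb{F}}
\def\z{\bm{z}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Point-Conic Incidence Bounds with the Optimal Main Term\\ over $\F_p$ and $\F_q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $m$ points and $n$ irreducible conics in $\F_p^2$ form at most $(4+\delta)mn/p+O_\delta(m^{5/9}n^{8/9}+m+n)$ incidences, for all $m,n$ and $\delta>0$. Over an arbitrary finite field $\F_q$, of any characteristic, we prove the bound $(4+\delta)mn/q+O_\delta(q^{4/5}m^{1/5}n^{4/5}+n)$. The constant $4$ is best possible in both bounds, and so is the error term of the second. As an application, we determine the maximum number of point-conic incidences asymptotically in two ranges of $m$ and $n$. The bounds extend to curves of any fixed degree.
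\end{abstract}

\section{Introduction}
Let $\F$ be a field, $\P$ a set of $m$ points and $\C$ a set of $n$ algebraic curves in $\F^2$. We write $I(\P,\C)$ for the number of pairs $(\z,C)\in\P\times\C$ with $\z\in C$. Throughout, irreducible means irreducible over the algebraic closure. For irreducible curves of degree $d$, B\'ezout's theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
I(\P,\C)\le d\,m^{1/2}n+m.
\end{equation}
Over $\mathbb R$, Szemer\'edi and Trotter \cite{ST} proved the bound $O((mn)^{2/3}+m+n)$ for lines, and the theorem of Pach and Sharir \cite{PS} gives $O(m^{5/9}n^{8/9}+m+n)$ for conics.

For lines over $\F_p$, Bourgain, Katz and Tao \cite{BKT} were the first to save a power over \eqref{eq:CS} when $m=n$, and Stevens and de Zeeuw \cite{SdZ} later reached $(mn)^{11/15}$. Recently Lewko \cite{Lew}, and independently Miao and Xie \cite{MX}, proved the Szemer\'edi--Trotter bound in characteristic $p$ with an additional term $mn/p$. Le Quang-Ham \cite{LQH} extended this to two-parameter families of curves. These results say little when the characteristic is small. In that case one has Vinh's bound \cite{Vinh} for lines in $\F_q^2$,
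\begin{equation}\label{eq:Vinh}
I(\P,\C)\le \frac{mn}{q}+(qmn)^{1/2}.
\end{equation}

Arbitrary sets of irreducible conics were first treated by Mohammadi, Pham and Warren \cite{MPW}. Their main theorem states that in $\F_p^2$, if $m\ll p^{15/13}$, then
\begin{equation}\label{eq:MPW}
I(\P,\C)\ll (mn)^{23/27}+m^{13/9}n^{12/27}+n.
\end{equation}
They fix points of $\P$ until the conics through them can be treated as lines. By combining this argument with Lewko's theorem, Makhul and Warren \cite{MW} obtained, for odd $p$,
\begin{equation}\label{eq:MW}
I(\P,\C)\ll (mn)^{5/6}+mn^{3/4}+n+\frac{mn}{p}.
\end{equation}

In this paper we interpolate directly on the variety of all incident point-curve pairs. This gives better exponents, works in every finite field, and identifies the correct coefficient of the main term.

\subsection{Point-conic incidence bounds over prime fields}

\begin{theorem}\label{thm:prime}
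Let $\delta>0$. For any set $\P$ of $m$ points and any set $\C$ of $n$ irreducible conics in $\F_p^2$,
\[
I(\P,\C)\le (4+\delta)\frac{mn}{p}+O_\delta\big(m^{5/9}n^{8/9}+m+n\big).
\]
The constant $4$ cannot be lowered.
\end{theorem}

The error term is the Pach--Sharir bound, with no loss. Its first term is smaller than that of \eqref{eq:MW} by the factor $(m^5/n)^{1/18}$, and $n\le m^5$ is the whole non-trivial range. For $m=n\le p^{9/5}$ we obtain $O(n^{13/9})$, whereas \eqref{eq:MPW} and \eqref{eq:MW} do not improve on $n^{3/2}$ there. The coefficient of $mn/p$ is $1$ for lines \cite{Lew}, so the constant $4$ is a real difference between lines and conics.

We do not claim that the exponents $5/9$ and $8/9$ are optimal when $m^4n$ is much smaller than $p^9$. Over $\mathbb R$ they were improved by Sharir and Zahl \cite{SZ}, and we have not been able to do the same over $\F_p$.

\subsection{Incidence bounds over arbitrary finite fields}
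Our second theorem is an analogue of \eqref{eq:Vinh} for conics. It has no condition on the characteristic.

\begin{theorem}\label{thm:Fq}
Let $\delta>0$. For any set $\P$ of $m$ points and any set $\C$ of $n$ irreducible conics in $\F_q^2$,
\[
I(\P,\C)\le (4+\delta)\frac{mn}{q}+O_\delta\big(q^{4/5}m^{1/5}n^{4/5}+n\big).
\]
The constant $4$ cannot be lowered, and the error term is attained when $q$ is a large odd square.
\end{theorem}

The bound in \cite[Theorem 1.5]{MPW} is $O(mn/q+q^{1/5}(mn)^{4/5}+n)$. For $m\ge q$ we improve its second term by the factor $(m/q)^{3/5}$. The estimate $I(\P,\C)\ll mn/q$ therefore holds once $m^4n\ge q^9$, rather than $mn\ge q^6$. For $m=n$ the new condition is $n\ge q^{9/5}$.

Since the constant is exact, we can solve the extremal problem asymptotically for large sets. Let $I_q(m,n)$ be the maximum number of incidences between $m$ points and $n$ irreducible conics in $\F_q^2$.

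\begin{theorem}\label{thm:max}
Let $q\to\infty$ through odd prime powers, and let $m\le q^2/5$. Then
\[
I_q(m,n)=\begin{cases}
(4+o(1))\,mn/q &\text{if } m^4n/q^9\to\infty \text{ and } n\le q^2/5,\\
(2+o(1))\,mn/q &\text{if } m^3n/q^8\to\infty \text{ and } n\le q^3/5.
\end{cases}
\]
\end{theorem}

\subsection{Circles, parabolas and curves of higher degree}
A plane curve of degree $d$ is given by its coefficient vector in $\mathbb P^N$, where $N=d(d+3)/2$. All the upper bounds above are cases of the next theorem. From now on, implied constants may depend on $d$, $\delta$ and $\deg W$. Those written $O_d$ or $\ll_d$ depend on $d$ alone.

\begin{theorem}\label{thm:general}
Let $\F$ have characteristic $p>0$ and let $\delta>0$. Let $\P$ be a set of $m$ points and $\C$ a set of $n$ irreducible curves of degree $d$ in $\F^2$, whose coefficient vectors lie on an irreducible variety $W\subseteq\mathbb P^N$ of dimension $s\ge2$.
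\begin{itemize}
\item[(a)] If $\F=\F_q$, then for each integer $1\le i<s$, with $\tau=s-i+1$,
\[
I(\P,\C)\le\Big(\frac{d^2}{i}+\delta\Big)\frac{mn}{q}+O\big((q^{s-1}m)^{1/\tau}n^{1-1/\tau}+n\big).
\]
\item[(b)] There is $\sigma=O(1)$ such that
\[
I(\P,\C)\le \sigma\,\frac{mn}{p}+O\big(m^{\frac{s}{2s-1}}n^{\frac{2s-2}{2s-1}}+m+n\big).
\]
If $\F=\F_p$, one may take $\sigma=d^2+\delta$.
\end{itemize}
\end{theorem}

Arbitrary conics have $s=5$. Circles, parabolas $y=ax^2+bx+c$ and hyperbolas $(x-a)(y-b)=c$ have $s=3$.

In the proof we construct a polynomial that vanishes to high order at each point of $\P$ along all members of the family through that point. This idea comes from Lewko \cite{Lew} and from the hidden-derivative method of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}. We apply it on subvarieties of decreasing dimension, using the Hilbert function estimates of Chardin and Philippon \cite{Cha,CP}. To deal with small characteristic we use the Frobenius map, in the manner of Stepanov \cite{Ste} and St\"ohr and Voloch \cite{SV}. The exact constant also needs transverse multiplicities, as in the decoder of Guruswami and Sudan \cite{GS}.

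\section{Algebraic preliminaries}
We work over the algebraic closure $\Omega$ of $\F$. Let $R=\Omega[\z,w]$, where $\z=(x,y)$ and $w=(w_1,\dots,w_N)$. A polynomial has \emph{bidegree} $(D,E)$ if its degree is at most $D$ in $\z$ and at most $E$ in $w$. Let $U(D,E)$ be the space of these polynomials. For a closed set $Y\subseteq\mathbb A^{2+N}$, let $\I(Y)$ be its ideal and let $h_Y(D,E)$ be the dimension of $U(D,E)$ modulo $\I(Y)$. We write $Z(\cdot)$ for zero sets.

Suppose $Y$ has pure dimension $r$. Let $H,H'$ be the two hyperplane classes of $\mathbb P^2\times\mathbb P^N$, and put $\beta_j=H^jH'^{\,r-j}\cdot\overline Y\ge0$. In the embedding given by $U(D,E)$, the degree of $Y$ is
\begin{equation}\label{eq:deg}
\deg_{D,E}Y=E^r\beta_0+rDE^{r-1}\beta_1+\tbinom r2D^2E^{r-2}\beta_2.
\end{equation}
If $Y$ is irreducible and $F\in U(\nu D,\nu E)\setminus\I(Y)$, then by B\'ezout's theorem the components of $Y\cap Z(F)$, counted with multiplicity, have total degree at most $\nu\deg_{D,E}Y$.

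We quote two results.
\begin{itemize}
\item (Chardin \cite{Cha}.) On an affine variety of pure dimension $r$ and degree $\Delta$, the polynomials of degree at most $\nu$ span a space of dimension at most $\binom{\nu+r}{r}\Delta$.
\item (Wiebe \cite{Wie}; see also \cite{SS}.) If $\alpha$ is an isolated zero of the $e$ polynomials $f_a=\sum_bf_{ab}\,(X_b-\alpha_b)$ in $e$ variables, then $\det(f_{ab})$ is non-zero in the local ring at $\alpha$ modulo $(f_1,\dots,f_e)$.
\end{itemize}

Call $Y$ \emph{$(D,E)$-bounded} if it is a union of irreducible components of the zero set of some subset of $U(D,E)$. Part (ii) below is a bigraded form of the bound in \cite{CP}.

\begin{lemma}\label{lem:hilb}
Let $Y$ have pure dimension $r$ and codimension $c$, and let $\nu_0=2N+4$.
\begin{itemize}
\item[(i)] We have $h_Y(\nu D,\nu E)\le\binom{\nu+r}{r}\deg_{D,E}Y$.
\item[(ii)] If $Y$ is $(D,E)$-bounded and $\nu\ge\nu_0$, then $h_Y(\nu D,\nu E)\ge\binom{\nu-\nu_0+r}{r}\deg_{D,E}Y$.
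\item[(iii)] If $Y$ is $(D,E)$-bounded and irreducible, then some $G_1,\dots,G_c$ of bidegree $O_d(D,E)$ generate $\I(Y)$ at the generic point of $Y$.
\item[(iv)] Every closed set $\Gamma$ satisfies $h_\Gamma(\nu D,\nu E)\le(2\nu)^{N+2}h_\Gamma(D,E)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is Chardin's bound.

For (ii), take generic linear combinations $F_1,\dots,F_c$ of the given equations, so that each component of $Y$ is a component of $Z(F_1,\dots,F_c)$. Take generic $u_1,\dots,u_r\in U(D,E)$. They map $Y$ finitely onto $\mathbb A^r$ with total degree $\deg_{D,E}Y$. Over $L=\Omega(T_1,\dots,T_r)$, the components of $Y$ become isolated zeros of
\[
(f_1,\dots,f_{N+2})=(F_1^2,\dots,F_c^2,\ u_1-T_1,\dots,u_r-T_r).
\]
Let $\mathcal A$ be the product of the local rings of this system at these zeros. It is a finite $L$-algebra, and we claim that $U(\nu_0D,\nu_0E)$ spans it.

Write $X=(\z,w)$ and $f_a(X)-f_a(X')=\sum_bf_{ab}(X,X')(X_b-X_b')$, using divided differences. The determinant $\Theta=\det(f_{ab})$ has bidegree $(\nu_0D,\nu_0E)$ in $X$. By Cramer's rule, each $X_b-X_b'$ annihilates $\Theta$ in $\mathcal A\otimes\mathcal A$. Hence $\varphi\mapsto(1\otimes\varphi)\Theta$ is an $\mathcal A$-linear map $\mathcal A^*\to\mathcal A$. Over $\overline L$, each minimal submodule of $\mathcal A^*$ is spanned by evaluation at a zero $\alpha$, and its image $\Theta(X,\alpha)$ is non-zero by Wiebe's theorem. The map is therefore injective, hence surjective, and the claim follows.

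The algebra $(R/\I(Y))\otimes_{\Omega[u]}L$ is a quotient of $\mathcal A$ of dimension $\deg_{D,E}Y$. Choose a basis for it in $U(\nu_0D,\nu_0E)$, and multiply this basis by the monomials of degree at most $\nu-\nu_0$ in $u_1,\dots,u_r$. The products are independent over $\Omega$ modulo $\I(Y)$, which proves (ii).

For (iii), choose $\nu=O_d(1)$ with $2\binom{\nu-\nu_0+r}{r}>\binom{\nu+r}{r}$. Suppose $\I(Y)\cap U(\nu D,\nu E)$ does not generate $\I(Y)$ at the generic point. By Nakayama's lemma, it lies in an $\I(Y)$-primary ideal $\mathfrak q\supseteq\I(Y)^2$ of length two. Since $F_l^2\in\mathfrak q$, the previous paragraph applies to $\mathfrak q$ and gives twice the lower bound in (ii). But $\mathfrak q$ and $\I(Y)$ have the same intersection with $U(\nu D,\nu E)$, so this contradicts (i). Finally, any generating set of the maximal ideal of the regular local ring $R_{\I(Y)}$ contains one of size $c$.

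For (iv), give $x,y$ weight $1/D$ and each $w_l$ weight $1/E$, and fix a monomial order refining the weight. Then $h_\Gamma(\nu D,\nu E)$ is at most the number of standard monomials of $\I(\Gamma)$ of weight at most $2\nu$. Dividing all exponents by $2\nu$ and rounding down sends these to standard monomials in $U(D,E)$. This map is at most $(2\nu)^{N+2}$-to-one.
\end{proof}

The next lemma is implicit differentiation with control of degrees, in any characteristic.

\begin{lemma}\label{lem:diff}
Let $G_1,\dots,G_c\in U(D,E)$. Split the variables into $v=(v_1,\dots,v_c)$ and $t=(t_1,\dots,t_r)$, and suppose $J=\det(\partial G/\partial v)\ne0$. For each $\gamma\in\Omega^r$ there is an $\Omega$-algebra homomorphism
\[
R\to R[[T]],\qquad F\mapsto\sum_{b\ge0}(\theta_b^\gamma F)\,T^b,\qquad \theta^\gamma_0F=F,
\]
which fixes every $G_l$ and sends $t$ to $t+J^2T\gamma$. The operator $\theta^\gamma_b$ raises bidegrees by $O_d(bD,bE)$, and $\theta^\gamma_1$ is a derivation that depends linearly on $\gamma$.
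\end{lemma}

\begin{proof}
We send $v$ to $v+J\xi$. Expand the equation $G(t+J^2T\gamma,v+J\xi)=G(t,v)$, multiply by the adjugate of $\partial G/\partial v$, and divide by $J^2$. This gives $\xi=\sum e_{a,\alpha}T^a\xi^\alpha$, where each term has $a\ge1$ or $|\alpha|\ge2$, and $e_{a,\alpha}\in R^c$ has bidegree $\lambda(a+|\alpha|)(D,E)$ for some $\lambda=O_d(1)$. This recursion has a unique solution $\xi=\sum_{b\ge1}\xi_bT^b$. By induction $\xi_b$ has bidegree $2\lambda(2b-1)(D,E)$, and $\xi_1$ is linear in $\gamma$.
\end{proof}

\begin{lemma}\label{lem:indep}
Let $C$ be an irreducible plane curve of degree $d$, and let $q$ be a power of $p$. Let $f_l\in\Omega[C]$ be linearly independent over $\Omega$. Let $h_l\in\Omega[C]$ be given by polynomials of degree less than $q/d$, and not all zero. Then $\sum h_lf_l^q\ne0$ on $C$.
\end{lemma}

\begin{proof}
Fix a smooth point of $C$. After a linear change of the $f_l$, and the corresponding change of the $h_l$, the $f_l$ have distinct orders there. By B\'ezout's theorem, each non-zero $h_l$ has order in $[0,q)$. So the non-zero terms of the sum have distinct orders.
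\end{proof}

\section{The number of $k$-rich curves}
In the setting of Theorem \ref{thm:general}, let $\C_k$ be the set of curves of $\C$ containing at least $k$ points of $\P$.

\begin{theorem}\label{thm:rich}
There is $K=O(1)$ such that the following hold for $k\ge K$.
\begin{itemize}
\item[(a)] If $\F=\F_q$, $1\le i<s$ and $k\ge(d^2/i+\delta)m/q$, then $|\C_k|\ll q^{s-1}m/k^{s-i+1}$.
\item[(b)] If $Km/p\le k\le2d\sqrt m$, then $|\C_k|\ll m^s/k^{2s-1}$.
\end{itemize}
\end{theorem}

We prove the two parts together. In case (b) we put $q=p$ and $i=1$.

\subsection{Reductions and parameters}
The constants are chosen in the following order. The integer $A\ge2\nu_0$ is large in terms of $d$. The number $0<\eta<1/2$ satisfies $(1-\eta)^2(d^2+\delta)>d^2$. Then $\kappa>0$ is small in terms of $d,A,\eta$. Finally, the integers $A'$ and $K$ are large in terms of all of these.

We may assume that $\C_k$ is non-empty, so that $k\le m$, and $k\le dq$ in case (a). By \eqref{eq:CS},
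\begin{equation}\label{eq:veryrich}
I(\P,\C_k)\le2m\qquad\text{if }k\ge2d\sqrt m.
\end{equation}
This implies (a) for such $k$, so we assume $k\le2d\sqrt m$ in both cases.

Next, an irreducible variety $W'\subseteq\mathbb P^N$ of dimension $j$ contains at most $(2m/k)^j\deg W'$ members of $\C_k$. Indeed, if it contains two, then all but $d^2\le k/2$ points of $\P$ define proper hyperplane sections of $W'$, and we apply induction on $j$ to these sections. Thus $|\C_k|\ll(m/k)^s$, and in case (a) we may assume $m\ge q/\kappa$.

Split $\C_k$ into $O_d(1)$ classes according to a non-zero coefficient and a non-zero partial derivative of the equation, and consider one class. After exchanging $x$ and $y$ if necessary, each curve $C$ has the equation $g(\z,w_C)=0$ with $w_C\in\F^N$, where
\[
g(\z,w)=M_0(\z)+\sum_{l=1}^Nw_lM_l(\z),
\]
the $M_l$ are the monomials of degree at most $d$ in some order, and $g_y$ does not vanish identically on $C$. The functions $M_1,\dots,M_N$ are linearly independent on $C$, and $x$ is non-constant on $C$. We identify $C$ with $C\times\{w_C\}$, which lies in the $(s+1)$-dimensional variety
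\[
\mathcal X=\{(\z,w): w\in W,\ g(\z,w)=0\}.
\]
For the rest of this section, \emph{curve} means one of these lifted members of $\C_k$.

Where $g_y\ne0$, the functions $(x,g,w)$ are \'etale coordinates on $\mathbb A^{2+N}$. Let $\mathcal D_b$ be the $b$-th Hasse derivative with respect to $x$ in these coordinates, and put $\partial_b=g_y^{2b}\mathcal D_b$. By Lemma \ref{lem:diff} with $G_1=g$, the operator $\partial_b$ preserves $R$ and raises both degrees by $O_d(b)$. At a point of a curve $C$ with $g_y\ne0$, the function $F|_C$ vanishes to order at least $\mu$ if $\partial_bF$ vanishes there for all $b<\mu$.

In case (a), let $Q$ be the least power of $p$ with $Q\ge q/(\kappa k)$, so that $p\le Q\le q$. In case (b), let $Q=p$. Put
\[
D_{s+1}=\lceil\min\{m/k,\kappa q\}\rceil,\qquad
E_{s+1}=\deg W\cdot\begin{cases}\lceil q/(\kappa k)\rceil&\text{in case (a)},\\ \lceil D_{s+1}/k\rceil&\text{in case (b)},\end{cases}
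\]
and $(D_{r-1},E_{r-1})=(AD_r,AA'E_r)$ for $2\le r\le s+1$. By the reductions above, $d\le D_{s+1}$ and $E_{s+1}\ll D_{s+1}$. The variety $\mathcal X$ is the zero set of a subset of $U(D_{s+1},E_{s+1})$. Each pair $(D,E)=(D_r,E_r)$ satisfies
\begin{equation}\label{eq:par}
D\ll_d\kappa q,\qquad E\ge D/k,\qquad \min\{D,E\}\ge Q/p.
\end{equation}
In particular, Lemma \ref{lem:indep} applies to coefficients $h_l$ of degree $O_d(D)$.

\subsection{Good points}
In this subsection and the next, fix $2\le r\le s+1$, put $(D,E)=(D_r,E_r)$, and let $Y\subseteq\mathcal X$ be an irreducible $(D,E)$-bounded variety of dimension $r$ that contains a curve. Take $G_1,\dots,G_c$ from Lemma \ref{lem:hilb}(iii). Some maximal minor $J$ of their Jacobian matrix is not in $\I(Y)$. Let $\theta_b^\gamma$ be the corresponding operators from Lemma \ref{lem:diff}.

Call a curve $C\subseteq Y$ \emph{regular} if $J$ does not vanish identically on $C$. Near the generic point of a regular curve, $Y$ is smooth and is defined by the $G_l$. Let $\Lambda\subseteq\Omega(C)^N$ be the projection to the $w$-coordinates of the tangent space of $Y$ at this generic point. Since $g\in\I(Y)$, the kernel of this projection is the tangent line of $C$. Therefore $\dim\Lambda=r-1$. The space $\Lambda$ is spanned by the vectors $\theta_1^\gamma w|_C$, whose entries are polynomials of degree $O_d(D)$.

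Call $Y$ \emph{stable} if $\partial_bG_l\in\I(Y)$ for all $l$ and all $b\le Q/p$.

For $\z\in\P$, let $Y_{\z}\subseteq\mathbb A^N$ be the union of the $(r-2)$-dimensional components of the fibre of $Y$ over $\z$. Write $\beta=\beta_2$, as in \eqref{eq:deg}. The classes $H,H'$ have no base points, so their intersection numbers bound the number of isolated intersection points \cite[Section 12.2]{Ful}. Hence $\deg Y_{\z}\le\beta$. We call $\z\in\P\cap C$ a \emph{good point} of $C$ if $g_y(\z,w_C)\ne0$ and $w_C\in Y_{\z}$.

\begin{lemma}\label{lem:good}
If $Y$ is stable, then every regular curve has at least $(1-\eta)k$ good points.
\end{lemma}

\begin{proof}
By the Leibniz rule, the ideal $\I(Y)R[1/g_y]$ is preserved by $\mathcal D_b$ for $b\le Q/p$. It is then preserved for all $b<Q$, because each such $\mathcal D_b$ is a constant multiple of a product of the operators $\mathcal D_1,\mathcal D_p,\dots,\mathcal D_{Q/p}$.

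Let $C$ be regular, and discard its $O_d(1)$ points with $g_y=0$. At any other point, with first coordinate $x_0$, the completed local ring of $\mathbb A^{2+N}$ is $\Omega[[\epsilon,g,\xi]]$, where $\epsilon=x-x_0$ and $\xi=w-w_C$. Write an element of the ideal of $Y$ as $\sum_{a<Q}\epsilon^aF_a$ with $F_a\in\Omega[[\epsilon^Q,g,\xi]]$. Applying $\mathcal D_{Q-1},\mathcal D_{Q-2},\dots$ in turn shows that every $F_a$ lies in the ideal. So the ideal has generators whose Jacobian matrix, restricted to $C=\{g=\xi=0\}$, has entries in $\Omega[[\epsilon^Q]]$. This has two consequences.

First, suppose $Y$ is singular at the point. Then all $c\times c$ minors of this matrix vanish at $\epsilon=0$, hence to order at least $Q$. The function $J|_C$ lies in the ideal of these minors. Thus $C$ contains only $O_d(D/Q)$ such singular points, and we discard them.

Second, $\Lambda$ is defined over $\Omega((\epsilon^Q))$. Let $\lambda$ be a vector of its reduced echelon basis. The entries of $\lambda$ lie in $\Omega(C)\cap\Omega((\epsilon^Q))$, which is the field of $Q$-th powers in $\Omega(C)$. By Cramer's rule they are ratios of polynomials of degree $O_d(D)$. So $\lambda_l=\rho_l^Q$, where $\rho_l$ has $O_d(D/Q)$ poles, counted with multiplicity. We discard these poles.

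Put $\psi=\sum_l\lambda_lM_l$. In case (b), each $\rho_l$ has fewer than one pole by \eqref{eq:par}, so $\lambda$ is a non-zero constant vector and $\psi$ has at most $d^2$ zeros. In case (a), consider
\[
\Psi=\sum_l\rho_lM_l^{q/Q},\qquad\text{so that}\qquad\Psi^Q=\sum_l\lambda_lM_l^q.
\]
Lemma \ref{lem:indep}, applied after clearing denominators, shows that $\Psi\ne0$. Hence $\Psi$ has $O_d(q/Q)$ zeros. At a point $\z\in\F_q^2$ we have $\psi(\z)=\Psi(\z)^Q$. In either case, we discard the $O_d(q/Q)$ points of $\P$ at which $\psi$ vanishes.

In total we have discarded $O_d(q/Q)\le\eta k$ points. At each remaining point, $Y$ is smooth, and its tangent space contains the vector $(0,-\psi/g_y,\lambda)$ and the tangent vector of $C$. These project to a basis of the $\z$-plane. So the fibre of $Y$ has dimension $r-2$ there, and the point is good.
\end{proof}

\subsection{Interpolation}
We now show that the curves in $Y$ have a much smaller Hilbert function than $Y$ itself. Put $(D',E')=(AD,AA'E)$ and $\varepsilon=1/(2^{N+2}(N+1)!)$.

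\begin{proposition}\label{prop:step}
After removing $O(k^{i-1}\deg_{D,E}Y/D)$ of the curves in $Y$, the union $\Gamma$ of the others satisfies
\[
h_\Gamma(D',E')\le\varepsilon\deg_{D',E'}Y.
\]
\end{proposition}

\begin{proof}
Suppose $F\notin\I(Y)$ has bidegree $O_d(D,E)$. B\'ezout's theorem and Lemma \ref{lem:hilb}(i), applied with the pair $(D,A'E)$, give
\begin{equation}\label{eq:hyper}
h_{Y\cap Z(F)}(D',E')\le O_d(1/A)\deg_{D',E'}Y\le\tfrac{\varepsilon}{2}\deg_{D',E'}Y.
\end{equation}
This determines the choice of $A$. If $Y$ is not stable, take $F=\partial_bG_l\notin\I(Y)$ with $b\le Q/p$. This polynomial vanishes on every curve in $Y$ and has bidegree $O_d(D,E)$ by \eqref{eq:par}, so we are done. Taking $F=J$ accounts for the curves that are not regular. It therefore suffices to prove the proposition with $\varepsilon/2$ in place of $\varepsilon$, for the regular curves of a stable $Y$. We may assume that there is such a curve, and then $\beta>0$ by Lemma \ref{lem:good}.

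Let $a$ be a large integer, and put $D^*=aD$, $E^*=a^2E$ and $S=\beta(E^*)^{r-2}/(r-2)!$. Lemma \ref{lem:hilb}(ii) for the pair $(D,aE)$, together with \eqref{eq:deg}, gives
\[
h_Y(D^*,E^*)\ge(1-O_d(1/a))\,\tfrac12(D^*)^2S.
\]
Given $\gamma\in\Omega^r$ and integers $b_0\le a$ and $\mu_0,\dots,\mu_{b_0}\ll_daE$, we impose on $F\in U(D^*,E^*)$ the conditions
\begin{equation}\label{eq:cond}
(\partial_j\theta_b^\gamma F)(\z,\cdot)=0\ \text{ on }Y_{\z}\qquad(\z\in\P,\ 0\le b\le b_0,\ 0\le j<\mu_b).
\end{equation}
Each of these polynomials has degree at most $E^*+O_d(aE)$ in $w$. By Chardin's bound, each triple $(\z,b,j)$ imposes at most $(1+O_d(1/a))S$ linear conditions. Hence \eqref{eq:cond} has a solution $F\notin\I(Y)$ provided that
\begin{equation}\label{eq:count}
m\sum_b\mu_b<(1-O_d(1/a))\,\tfrac12(D^*)^2.
\end{equation}
For such an $F$, the function $\theta_b^\gamma F|_C$ vanishes to order at least $\mu_b$ at every good point of $C$.

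\emph{Case 1: $m/k\le\kappa q$.} This always holds in case (b). Here $m/k\le D$ and $m\le4d^2D^2$. Take $b_0=0$ and $\mu_0=\lfloor2dD^*/k\rfloor+1$. Then $m\mu_0\ll_daD^2$, so \eqref{eq:count} holds for some $a=O_d(1)$. On a regular curve, $F$ has at least $\mu_0k/2>dD^*$ zeros with multiplicity, so it vanishes identically. Now \eqref{eq:hyper} applies.

In the remaining two cases we are in case (a), and $\kappa q\le D$.

\emph{Case 2: $m/k>\kappa q$ and $r\le i+1$.} By B\'ezout's theorem, $Y_{\z}$ has at most $\beta q^{r-2}$ points in $\F_q^N$. Counting good points shows that there are at most $2(m/k)\beta q^{r-2}$ regular curves. Since $m/k\ll q\ll D$ and $q\le kE$, this is $O(k^{i-1}\deg_{D,E}Y/D)$ by \eqref{eq:deg}. We remove all of them.

\emph{Case 3: $m/k>\kappa q$ and $r\ge i+2$.} The polynomial $\Phi=g(x^q,y^q,w)$ vanishes on every curve, because $w_C\in\F_q^N$. For a regular curve $C$, put
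\[
\phi_\gamma=\theta_1^\gamma\Phi|_C=\sum_l(\theta_1^\gamma w_l)\,M_l^q.
\]
This is linear in $\gamma$, and it is non-zero for some $\gamma$ by Lemma \ref{lem:indep}. Fix a generic $\gamma$. Then at each good point of each regular curve, $\phi_\gamma$ has the least order among all the $\phi_{\gamma'}$. On the smooth projective model of $C$, let $\Pi$ be the least effective divisor that bounds the poles of all the ratios $\phi_{\gamma'}/\phi_\gamma$. Its support contains no good point. We claim that
\begin{equation}\label{eq:Pi}
\deg\Pi\ge(r-2)q-O_d(D).
\end{equation}
To see this, take a smooth affine point $\z_0\in C$ with $\phi_\gamma(\z_0)\ne0$. The span of $M_1,\dots,M_N$ has a basis with distinct orders at $\z_0$. So $r-2$ linear conditions with constant coefficients on a polynomial vector $\lambda$ force $\phi^*=\sum\lambda_lM_l^q$ to vanish to order at least $(r-2)q$ at $\z_0$. Since $\dim\Lambda=r-1$, Cramer's rule gives a non-zero solution $\lambda=\sum_jh_j\,\theta_1^{\gamma_j}w|_C$, where the $h_j$ are polynomials of degree $O_d(D)$. By Lemma \ref{lem:indep}, $\phi^*\ne0$. The function $\phi^*/\phi_\gamma=\sum_jh_j\phi_{\gamma_j}/\phi_\gamma$ has at most $\deg\Pi+O_d(D)$ poles, which proves \eqref{eq:Pi}.

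Put $q'=(1-\eta)iq$ and $k'=(1-\eta)k$, and choose
\[
b_0=\lfloor dD^*/q'\rfloor,\qquad\mu_b=\lfloor(dD^*-bq')/k'\rfloor+1.
\]
Since $D^*\ge a\kappa q$ and $k\le dq$, we have
\[
m\sum_b\mu_b\le(1+O(1/a))\,\frac{d^2m}{q'k'}\cdot\frac{(D^*)^2}{2},
\qquad\text{where}\qquad
\frac{d^2m}{q'k'}\le\frac{d^2}{(1-\eta)^2(d^2+\delta)}<1.
\]
This is where the constant $d^2/i$ is used. So \eqref{eq:count} holds for some $a=O(1)$, and we obtain a solution $F\notin\I(Y)$ of \eqref{eq:cond}.

Let $C$ be regular, and work in the regular local ring of $Y$ at the generic point of $C$. The operators $\theta_b^{\gamma'}$ act on this ring. Since $\theta_1^\gamma\Phi$ is a unit, $\Phi$ is a prime element. It defines the unique component $V$ of $Y\cap Z(\Phi)$ that contains $C$. Write $F=\Phi^bF_1$, where $b=b(V)$ is the order of $F$ along $V$. For every $\gamma'$,
\begin{equation}\label{eq:lead}
\theta_b^{\gamma'}F\equiv(\theta_1^{\gamma'}\Phi)^bF_1\pmod\Phi.
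\end{equation}
In particular, $\theta_b^\gamma F\notin\I(V)$.

We show that $f=\theta_b^\gamma F|_C$ is nevertheless zero. Suppose not. Regard all the $\theta_b^{\gamma'}F|_C$ as forms of a common degree $D^*+O_d(bD)$. By \eqref{eq:lead}, their ratios to $f$ are the functions $(\phi_{\gamma'}/\phi_\gamma)^b$, so $f$ vanishes on $b\Pi$. By B\'ezout's theorem, \eqref{eq:Pi} and \eqref{eq:par},
\[
\sum_{\z\text{ good}}\ord_{\z}f\le dD^*+O_d(bD)-b\deg\Pi\le dD^*-bq'.
\]
If $b>b_0$, the right side is negative. If $b\le b_0$, the left side is at least $k'\mu_b>dD^*-bq'$. Both are impossible, so $f=0$.

The union $\Gamma$ of the regular curves therefore lies in $B=\bigcup_VV\cap Z(\theta^\gamma_{b(V)}F)$, which has pure dimension $r-2$. Both $\Phi$ and $F$ have bidegree $O(D,E)$, so B\'ezout's theorem gives
\[
\deg_{D,E}B\ll\sum_V(1+b(V))\deg_{D,E}V\ll\deg_{D,E}Y.
\]
By Lemma \ref{lem:indep}, a sum $\sum_{0\le j<A'}F_jx^{jq}$ with $F_j\in U(D',E')$ vanishes on $\Gamma$ only if every $F_j$ does. With Lemma \ref{lem:hilb}(i) and \eqref{eq:deg}, this yields
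\[
A'h_\Gamma(D',E')\le h_B(D'+A'q,E')\ll(A')^{r-2}\deg_{D,E}Y\le\deg_{D',E'}Y.
\]
The implied constant does not depend on $A'$. Taking $A'$ large completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rich}}
Let $\Gamma$ be a union of curves, and let $|\Gamma|$ be their number. Say that $\Gamma$ is \emph{$r$-confined} if none of its curves lies in a component of dimension greater than $r$ of $Z(\I(\Gamma)\cap U(D_r,E_r))$. This property passes to subsets. We prove by induction on $r$ that every $r$-confined $\Gamma$ satisfies
\begin{equation}\label{eq:ind}
|\Gamma|\ll k^{i-1}h_\Gamma(D_r,E_r)/D_r.
\end{equation}
If $r=1$, then $\Gamma$ is $(D_1,E_1)$-bounded and has degree $dD_1|\Gamma|$. So \eqref{eq:ind} follows from parts (ii) and (iv) of Lemma \ref{lem:hilb}.

Let $r\ge2$, and write $(D,E)=(D_r,E_r)$, $(D',E')=(D_{r-1},E_{r-1})$ and $h=h_\Gamma(D',E')$. Let $\mathcal Y$ be the union of those $r$-dimensional components of $Z(\I(\Gamma)\cap U(D',E'))$ that contain a curve of $\Gamma$. The curves of $\Gamma$ not contained in $\mathcal Y$ form an $(r-1)$-confined set, so there are $O(k^{i-1}h/D)$ of them.

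Since $\Gamma$ is $r$-confined, each component of $\mathcal Y$ is also a component of $Z(\I(\Gamma)\cap U(D,E))\subseteq\mathcal X$. Thus $\mathcal Y$ is $(D,E)$-bounded. Lemma \ref{lem:hilb}(ii), for the pair $(D,A'E)$ and $\nu=A$, gives
\[
2\varepsilon\deg_{D',E'}\mathcal Y\le h_{\mathcal Y}(D',E')\le h.
\]
Apply Proposition \ref{prop:step} to each component of $\mathcal Y$. After removing a further $O(k^{i-1}h/D)$ curves, we are left with $\Gamma'\subseteq\Gamma$ such that $h_{\Gamma'}(D',E')\le h/2$. The set $\Gamma'$ is again $r$-confined, so we may repeat the argument until no curve remains. Summing the geometric series gives $|\Gamma|\ll k^{i-1}h/D$, and Lemma \ref{lem:hilb}(iv) turns this into \eqref{eq:ind}.

The union of all the curves lies in $\mathcal X$ and is $(s+1)$-confined. By \eqref{eq:ind}, Lemma \ref{lem:hilb}(i) and \eqref{eq:deg},
\[
|\C_k|\ll k^{i-1}D_{s+1}E_{s+1}^{s-1}.
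\]
Here $D_{s+1}\ll m/k$, while $E_{s+1}\ll q/k$ in case (a) and $E_{s+1}\ll m/k^2$ in case (b). This gives both bounds. \qed

\section{Proof of the incidence bounds (Theorems \ref{thm:prime}, \ref{thm:Fq} and \ref{thm:general})}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For any $\Delta>0$, a dyadic decomposition gives
\begin{equation}\label{eq:dyadic}
I(\P,\C)\le\Delta n+\sum_{j\ge0}2^{j+1}\Delta\,|\C_{2^j\Delta}|.
\end{equation}
For (a), take $\Delta=(d^2/i+\delta)m/q+(q^{s-1}m/n)^{1/\tau}+K$. Since $\tau\ge2$, Theorem \ref{thm:rich}(a) bounds the sum by $O(q^{s-1}m/\Delta^{\tau-1})$, and the result follows.

For (b), let $\sigma=d^2+\delta$ if $\F=\F_p$, and $\sigma=K$ otherwise. We claim that
\[
|\C_k|\ll m^s/k^{2s-1}\qquad\text{for }\max\{K,\sigma m/p\}\le k\le2d\sqrt m.
\]
If $k\ge Km/p$, this is Theorem \ref{thm:rich}(b). Otherwise $\F=\F_p$ and $p<Km/k$, and it follows from Theorem \ref{thm:rich}(a) with $i=1$. By \eqref{eq:veryrich}, we may delete the curves with at least $2d\sqrt m$ points at a cost of $2m$ incidences. Now apply \eqref{eq:dyadic} with $\Delta=\sigma m/p+(m^s/n)^{1/(2s-1)}+K$. The sum is $O(m^s/\Delta^{2s-2})$, which gives (b).
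\end{proof}

The upper bounds in Theorems \ref{thm:prime} and \ref{thm:Fq} are the case $d=2$, $W=\mathbb P^5$, $i=1$. Their sharpness is proved in the next section.

\section{Applications and sharpness}
Throughout this section $q$ is odd.

\subsection{The maximum number of incidences}
We use two configurations. The first consists of the points $(u^2,v^2)$ with $u,v\in\F_q^*$, and the parabolas
\[
(y-a^2x-b^2)^2=4a^2b^2x,\qquad a,b\in\F_q^*.
\]
There are $(q-1)^2/4$ points and equally many parabolas. Each parabola is parametrised injectively by $u\mapsto(u^2,(au+b)^2)$, so it contains $q-2$ of the points. The proportion of incident pairs is therefore $(4+o(1))/q$. For this configuration the error terms in Theorems \ref{thm:prime} and \ref{thm:Fq} are $o(q^3)$, so the constant $4$ cannot be lowered in either theorem.

The second configuration consists of the $(q-1)^2/2$ points for which $xy$ is a non-zero square, and the conics
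\[
xy=(ax+by+c)^2,\qquad a,b\in\F_q,\ c\in\F_q^*.
\]
These are projections of plane sections of the cone $xy=z^2$ that avoid its vertex, so they are irreducible. Suppose two of the equations are proportional, say $xy-\ell^2=\lambda(xy-\ell'^2)$. Then $(1-\lambda)xy=\ell^2-\lambda\ell'^2$. If $\lambda\ne1$, factoring shows that $\ell$ has no constant term, which is excluded. So $\ell'=\pm\ell$, and there are $q^2(q-1)/2$ distinct conics. Each has at least $q-1$ affine points, of which at most two have $xy=0$. The proportion of incident pairs is therefore $(2+o(1))/q$.

\begin{proof}[Proof of Theorem \ref{thm:max}]
Choose $m$ points and $n$ conics uniformly at random from the first configuration in the first range, and from the second configuration in the second range. The expected number of incidences gives the lower bounds.

For the upper bounds, apply Theorem \ref{thm:general}(a) with $d=2$, $s=5$, and $i=1$ or $i=2$. The ratio of the error term to $mn/q$ is, respectively,
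\[
O_\delta\Big(\Big(\frac{q^9}{m^4n}\Big)^{1/5}+\frac qm\Big)\qquad\text{or}\qquad O_\delta\Big(\Big(\frac{q^8}{m^3n}\Big)^{1/4}+\frac qm\Big).
\]
The hypotheses force $m/q\to\infty$, so this ratio tends to zero. Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Sharpness of the error term in Theorem \ref{thm:Fq}}
Let $q=q_0^2$ be large. Take the points of $\F_{q_0}^2$ and the $q_0^5-q_0^2$ irreducible conics defined over $\F_{q_0}$. For $1\le t\le q_0/10$, form the union of $t$ translates of this configuration, by vectors from distinct cosets of $\F_{q_0}^2$.

The translated conics are distinct. Indeed, if $C$ and $C+\bm v$ are both defined over $\F_{q_0}$ and $\bm v\notin\F_{q_0}^2$, then $C$ is invariant under translation by the difference of $\bm v$ and its conjugate. It would then contain three collinear points.

Thus $m=tq$ and $n\asymp tq^{5/2}$. We have $I(\P,\C)\ge(q_0-1)n$ and $mn/q\le q_0n/10$, so
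\[
I(\P,\C)-5\,\frac{mn}{q}\gg tq^3\asymp q^{4/5}m^{1/5}n^{4/5}.
\]
The error term of Theorem \ref{thm:Fq} is therefore attained for every such $t$. For $t=\lfloor q_0/10\rfloor$ we have $m^4n\asymp q^9$, so the threshold $m^4n=q^9$ is also of the right order for general finite fields.

\begin{remark}
Apart from the exponents for small sets in $\F_p^2$, two questions remain open here. We do not know whether one may take $\delta=0$ in Theorems \ref{thm:prime} and \ref{thm:Fq}. We also do not know the asymptotic behaviour of $I_q(m,n)$ between the two ranges of Theorem \ref{thm:max}.
\end{remark}

\end{document}
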